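# Sobolev extension domains: all orders from the first, and one-sided self-improvement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shvartsman gave a curve condition, subhyperbolicity, that is sufficient for Sobolev extension of all orders when $p>n$. We replace it by a necessary and sufficient condition. For $p\ge n$, we show that every $W^{1,p}$-extension domain has a single linear extension operator for all $W^{k,q}$ with $k\ge1$ and $p\le q\le\infty$. For all $k\ge 1$ and $1<p<\infty$, we show that every $W^{k,p}$-extension domain is a $W^{k,p+\varepsilon}$-extension domain. The exponent cannot in general be lowered: we construct counterexamples to the range $q<p$ in Shvartsman's theorem. They also answer his question on self-improvement of subhyperbolic domains in the negative.

## 1. Introduction

Let $n\ge2$, let $\Omega\subsetneq\mathbb R^n$ be a domain, and put $d(z)=\operatorname{dist}(z,\partial\Omega)$ and $\Omega(x,r)=\Omega\cap B(x,r)$. We call $\Omega$

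- a *$W^{k,p}$-extension domain* if $W^{k,p}(\Omega)=W^{k,p}(\mathbb R^n)|_\Omega$ (extensions of comparable norm then exist, by the open mapping theorem);
- *regular* if $|\Omega(x,r)|\ge c_0r^n$ for all $x\in\Omega$ and $0<r\le1$;
- *$\alpha$-subhyperbolic* if there are $C,\theta>0$ such that any $x,y\in\Omega$ with $|x-y|\le\theta$ are joined by a curve $\gamma\subset\Omega$ with $\int_\gamma d^{\alpha-1}\,ds\le C|x-y|^\alpha$.

Let $\mathcal P_j$ be the space of polynomials of degree at most $j$. Put $\langle h\rangle_{x,r}=r^{-n}\int_{\Omega(x,r)}|h|$, and define Calderón's maximal function by
$$N_kf(x)=\sup_{r>0}\langle f\rangle_{x,r}+\sup_{r>0}r^{-k}\inf_{P\in\mathcal P_{k-1}}\langle f-P\rangle_{x,r},\qquad x\in\Omega .$$

### Previous results

Let $p>n$ and $\alpha=\frac{p-n}{p-1}$. Theorem 1.1 of Shvartsman [S] states that an $\alpha$-subhyperbolic domain is a $W^{k,q}$-extension domain for all $k$ and all $q>p^*$, for some $p^*<p$. The strongest related results known to me are the following.

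- **Higher order.** For bounded finitely connected planar domains and $p>2$, subhyperbolicity is also necessary, for each $k$ (Shvartsman–Zobin [SZ]). For $1<p<\infty$, an arbitrary domain is a $W^{k,p}$-extension domain if and only if it is regular and $\|N_kf\|_{L^p(\Omega)}\le C\|f\|_{W^{k,p}(\Omega)}$ (Hajłasz–Koskela–Tuominen [HKT], using [S06]).
- **First order.** The Morrey embedding for $p>n$ implies $W^{1,q}$-extension for $q>p$ (Koskela [K98]). For $n\le p<\infty$, $W^{1,p}$-extension is equivalent to regularity together with a local Poincaré inequality (García-Bravo–Ikonen–Zhu [GIZ]).
- **Operators independent of $k$.** These exist for Lipschitz domains (Stein [St]) and for Jones's $(\varepsilon,\delta)$-domains (Rogers [R]). On general $W^{1,p}$-extension domains, Frank–Koskela–Mishra [FKM] obtain one operator for $W^{1,p}$ and the Lebesgue spaces.
- **Openness in the exponent.** This is treated for planar domains of finite connectivity in [SZ] and [KRZ2], with the help of [S].

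### New results

Let $\mathcal W$ be the family of closed Whitney cubes of $\Omega$, with side lengths $\ell(Q)$, and let $p'=p/(p-1)$.

**Theorem A.** *Let $n<p<\infty$ and $\alpha=\frac{p-n}{p-1}$. For any domain $\Omega$ the following are equivalent.*

*(a) There are $C,\theta>0$ such that any $x,y\in\Omega$ with $d(x)/2\le|x-y|\le\theta$ are joined in $\Omega$ by a random rectifiable curve $\gamma$, taking finitely many values, with*
$$\sum_{Q\in\mathcal W}\ell(Q)^\alpha\,\mathbb P(\gamma\cap Q\ne\emptyset)^{p'}\le C|x-y|^\alpha .$$

*(b) There are $C,\theta>0$ such that $|u(x)-u(y)|\le C|x-y|^{1-n/p}\|u\|_{W^{1,p}(\Omega)}$ for all continuous $u\in W^{1,p}(\Omega)$ and $|x-y|\le\theta$.*

*(c) $\Omega$ is a $W^{1,p}$-extension domain.*

*(d) There is a single linear extension operator that is bounded from $W^{k,q}(\Omega)$ to $W^{k,q}(\mathbb R^n)$ for every $k\ge1$ and every $p\le q\le\infty$.*

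*The equivalence of (c) and (d) also holds for $p=n$.*

The main new assertion is (d). The equivalence of (b) and (c) can also be deduced from [K98] and [GIZ].

An $\alpha$-subhyperbolic domain satisfies (a) with a non-random curve (see §5), and (a) is strictly weaker. For instance, the complement of the discrete set $\bigcup_{j\ge1}\big(2^{-j}\mathbb Z^n\cap B(3je_1,1)\big)$ satisfies (c), but is not $\tau$-subhyperbolic for any $\tau<1$.

The next theorem has no geometric hypothesis and covers all $1<p<\infty$.

**Theorem B.** *Let $k\ge1$ and $1<p<\infty$.*

*(i) $\Omega$ is a $W^{k,p}$-extension domain if and only if it is regular and*
$$\lambda^p\,|\{x\in\Omega:N_kf(x)>\lambda\}|\le C\|f\|^p_{W^{k,p}(\Omega)}\qquad(\lambda>0,\ f\in W^{k,p}(\Omega)).\tag{W}$$

*(ii) In that case there is $\varepsilon>0$ such that $\Omega$ is a $W^{k,q}$-extension domain for every $q\in[p,p+\varepsilon]$. For $q\in[p-\varepsilon,p)$, it is one if and only if $W^{k,p}(\Omega)\cap W^{k,q}(\Omega)$ is dense in $W^{k,q}(\Omega)$.*

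*(iii) Every regular domain has one linear extension operator that is bounded on $W^{m,q}(\Omega)$ for all $m\ge1$ and $1<q\le\infty$ for which $\Omega$ is a $W^{m,q}$-extension domain.*

**Theorem C.** *Let $n\ge2$, $n<p<\infty$ and $\alpha=\frac{p-n}{p-1}$. There is a bounded $\alpha$-subhyperbolic domain in $\mathbb R^n$ that is not a $W^{1,q}$-extension domain for any $1\le q<p$, and is not $\tau$-subhyperbolic for any $0<\tau<\alpha$. If $n=2$, it is not a $W^{k,q}$-extension domain for any $k\ge1$ and $1\le q<p$.*

Thus **the range $p^*<q<p$ in [S, Theorem 1.1] is false as stated**, and the question (1.6) of [S] has a negative answer. The gap is that Theorem 3.1 and Corollary 4.2 of [S] are proved for functions with $\nabla^kf\in L^p$, and are then applied to $f\in W^{k,q}(\Omega)$. The range $q\ge p$ is unaffected.

Theorem B(ii) identifies the missing hypothesis. For example, $W^{1,\infty}(\Omega)$ is dense in $W^{1,q}(\Omega)$, $1\le q<\infty$, when $\Omega$ is bounded and Gromov hyperbolic in the quasihyperbolic metric. This includes bounded finitely connected planar domains [KRZ1]. For such domains, Theorems A and B restore extension of all orders for exponents slightly below $p$.

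**Sources of the methods.** Averaging Lipschitz truncations over many levels (§4) is an idea of Keith and Zhong [KZ]; see also [KLVZ]. For an operator depending on $k$, an estimate like Proposition 3 is in [S06]. Reproducing polynomials of all degrees with rapidly decaying tails follows [St] and [R]. Lemma 5 follows Koskela's localisation argument [K98]. The passage from (b) to (a) is a discrete form of the duality between modulus and measures on curves [ADS]. Sets whose removability depends on the exponent were constructed in [K99] and [KRZ1].

## 2. Standard facts

Write $D_kF=\sum_{|\beta|\le k}|\partial^\beta F|$. Let $M$ be the Hardy–Littlewood maximal operator; functions on $\Omega$ are extended by zero before $M$ is applied. It is bounded on $L^s$ for $1<s\le\infty$, and on weak $L^p$ for $1<p<\infty$. For a polynomial $P=\sum c_\beta(x-a)^\beta$, put $\|P\|_{a,r}=\sum|c_\beta|r^{|\beta|}$.

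**(F1)** A $W^{k,p}$-extension domain with $1\le p<\infty$ is regular [HKT]. A regular domain has $|\partial\Omega|=0$, by the Lebesgue density theorem.

**(F2)** If $\Omega$ is regular, $a\in\Omega$, $r\le5$ and $P\in\mathcal P_j$, then $\|P\|_{a,r}\le C(n,c_0,j)\langle P\rangle_{a,r}$. This is the Remez-type inequality of [BG].

**(F3)** If $F\in W^{k,1}_{\rm loc}(\mathbb R^n)$, then $N_k(F|_\Omega)\le CM(D_kF)$, by the Poincaré inequality on balls.

**(F4)** (Lipschitz truncation.) For $F\in W^{k,1}_{\rm loc}(\mathbb R^n)$ and $\lambda>0$, there is $F_\lambda\in W^{k,\infty}(\mathbb R^n)$ with $D_kF_\lambda\le C(n,k)\lambda$, and with $D_k(F-F_\lambda)=0$ a.e. on $\{M(D_kF)\le\lambda\}$. This is the standard consequence of the pointwise inequalities of [BH] and Whitney's theorem [St, Ch. VI].

## 3. One operator for all orders

In this section $\Omega$ is regular and $f$ is integrable on bounded subsets of $\Omega$. Constants $C$ depend only on $n,c_0,k$. For $y\in\Omega$, let $\pi_{y,t}\in\mathcal P_{k-1}$ minimise $\langle f-\pi\rangle_{y,t}$.

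**Lemma 1.** *For $0<t\le\rho\le5$ we have $\langle f-\pi_{y,t}\rangle_{y,\rho}\le C\rho^kN_kf(y)$. Moreover, $D_k\pi_{y,t}\le CN_kf(y)$ on $B(y,5)$.*

*Proof.* For $t\le t'\le\min(2t,5)$, (F2) gives
$$|\partial^\beta(\pi_{y,t}-\pi_{y,t'})(y)|\le Ct^{k-|\beta|}N_kf(y),\qquad|\beta|\le k-1.$$
Summing along $t,2t,4t,\dots,\rho$ gives $\|\pi_{y,t}-\pi_{y,\rho}\|_{y,\rho}\le C\rho^kN_kf(y)$, which proves the first claim. Taking $\rho=5$ gives $\langle\pi_{y,t}\rangle_{y,5}\le CN_kf(y)$, and (F2) gives the second. ∎

**Lemma 2.** *For $a\in\Omega$ and $0<r\le1$ there is a linear map $P_{a,r}$ from functions to polynomials, independent of $k$, with the following property. For every $k\ge1$, $y\in\Omega(a,4r)$, $0<t\le r$ and $|\beta|\le k$,*
$$|\partial^\beta(P_{a,r}f-\pi_{y,t})|\le Cr^{k-|\beta|}N_kf(y)\quad\text{on }B(a,r/2).$$

*Proof.* We choose numbers $1=R_0<R_1<\cdots$ depending only on $n$ and $c_0$. When $R_jr\le1$, let $\Pi_j$ be the orthogonal projection of $L^2(\Omega(a,R_jr))$ onto $\mathcal P_j$, extended to $L^1$. The identity $\int(\Pi_jh)^2=\int h\,\Pi_jh$ and (F2) give
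$$\|\Pi_jh\|_{a,R_jr}\le B_j\langle h\rangle_{a,R_jr},\qquad B_j=B_j(n,c_0).$$
Put $S_{-1}=0$ and $S_j=S_{j-1}+(I-S_{j-1})\Pi_j$. Then $S_j$ is the identity on $\mathcal P_j$. We claim that
$$\|(S_j-S_{j-1})h\|_{a,r}\le A_jR_j^{-j}\langle h\rangle_{a,R_jr},\tag{1}$$
where $A_j$ depends on $n,c_0,R_0,\dots,R_{j-1}$ but not on $R_j$.

Let $H$ be the homogeneous part of degree $j$ of $\Pi_jh$, expanded about $a$. Then
$$(S_j-S_{j-1})h=H-S_{j-1}H,\qquad \|H\|_{a,r}\le B_jR_j^{-j}\langle h\rangle_{a,R_jr}.$$
Also $\langle H\rangle_{a,R_ir}\le2^nR_i^j\|H\|_{a,r}$ for $i<j$. So (1) follows by induction, with $A_j=B_j\big(1+2^n\sum_{i<j}A_iR_i^{j-i}\big)$. For $j\ge1$ we set $R_j=\max(2R_{j-1},2^jA_j)$. Then
$$\sum_jA_jR_j^{k-j}<\infty\quad\text{for every }k.$$

Define $P_{a,r}=S_J$, where $J$ is the largest index with $R_Jr\le1$. Write $\pi=\pi_{y,t}$. Since $\Omega(a,R_jr)\subset\Omega(y,5R_jr)$, Lemma 1 and (1) give
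$$\|S_J(f-\pi)\|_{a,r}\le C\sum_{j\le J}A_jR_j^{-j}(R_jr)^kN_kf(y)\le Cr^kN_kf(y).$$
If $J\ge k-1$, then $S_J\pi=\pi$. Otherwise $r>1/R_{k-1}$, and the second part of Lemma 1 with (1) gives
$$\|S_J\pi-\pi\|_{a,r}\le CN_kf(y)\le Cr^kN_kf(y).$$
In both cases $\|P_{a,r}f-\pi\|_{a,r}\le Cr^kN_kf(y)$. Finally, every polynomial satisfies $|\partial^\beta P|\le C_\beta r^{-|\beta|}\|P\|_{a,r}$ on $B(a,r/2)$, with $C_\beta$ independent of the degree. ∎

**Proposition 3.** *There is a linear operator $E$, with $Ef=f$ on $\Omega$, such that the following holds for every $k\ge1$. If $N_kf\in L^s(\Omega)+L^\infty(\Omega)$ for some $1<s<\infty$, then $Ef\in W^{k,1}_{\rm loc}(\mathbb R^n)$ and*
$$D_kEf\le CM(N_kf)\quad\text{a.e.}$$

*Proof.* Let $\delta(x)=\operatorname{dist}(x,\Omega)$ and $r_\nu=2^{-\nu}$ for $\nu\ge0$. Choose smooth functions $\eta_\nu$ equal to $1$ on $\{\delta\le r_\nu/16\}$ and supported in $\{\delta\le r_\nu/8\}$. Choose smooth lattice partitions of unity $(\varphi_{\nu,i})_i$ whose supports have diameter at most $r_\nu/8$ and bounded overlap. All these functions can be taken with derivatives of order $m$ bounded by $C_mr_\nu^{-m}$.

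Keep only those $i$ for which $\operatorname{supp}\varphi_{\nu,i}$ meets $\operatorname{supp}\eta_\nu$. For each of them pick $a_{\nu,i}\in\Omega$ with $\operatorname{supp}\varphi_{\nu,i}\subset B(a_{\nu,i},r_\nu/2)$. Define the smooth functions
$$V_\nu f=\sum_i\varphi_{\nu,i}P_{a_{\nu,i},r_\nu}f,\qquad E_Lf=\sum_{\nu<L}(\eta_\nu-\eta_{\nu+1})V_\nu f+\eta_LV_Lf .$$
The coefficients of the polynomials in $E_Lf$ sum to $\eta_0$, and $E_Lf=0$ where $\delta>1/8$.

Fix $x$ with $\delta(x)\le1/8$, and put $t=\max(\delta(x),r_L)$. Boundedly many coefficients have $x$ in their support, and all of these have $t\le r_\nu\le32t$. For $y\in\Omega(x,3t)$, Lemma 2 and the Leibniz rule give
$$|\partial^\beta(E_Lf-\eta_0\pi_{y,t})(x)|\le Ct^{k-|\beta|}N_kf(y),\qquad|\beta|\le k.\tag{2}$$
By Lemma 1, $D_kE_Lf(x)\le CN_kf(y)$. Since $|\Omega(x,3t)|\ge c_0t^n$, averaging over $y$ gives
$$D_kE_Lf\le CM(N_kf)\in L^s_{\rm loc}(\mathbb R^n).\tag{3}$$

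For $x\notin\overline\Omega$, the sequence $E_Lf(x)$ is eventually constant, and we define $Ef(x)$ to be its limit. Let $x\in\Omega$ be a Lebesgue point of $f$ with $N_kf(x)<\infty$. By (F2), $|\pi_{x,t}(x)-f(x)|\le C\langle f-f(x)\rangle_{x,t}\to0$. Hence (2), with $y=x$, gives $E_Lf(x)\to f(x)$.

Since $|\partial\Omega|=0$, we have $E_Lf\to Ef$ a.e. The conclusion follows from (3), dominated convergence and weak compactness in $L^s_{\rm loc}$. ∎

If $\Omega$ is a $W^{k,q}$-extension domain with $1<q\le\infty$, then (F3) gives $\|N_kf\|_{L^q(\Omega)}\le C\|f\|_{W^{k,q}(\Omega)}$. With (F1) and Proposition 3, this proves Theorem B(iii) and the necessity in B(i).

## 4. Self-improvement: proof of Theorem B

**Proposition 4.** *Let $1<p<\infty$, and let $\Omega$ be regular and satisfy (W). There is $\varepsilon\in(0,p-1)$ such that*
$$\|Ef\|_{W^{k,q}(\mathbb R^n)}\le C\|f\|_{W^{k,q}(\Omega)}$$
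*whenever $|q-p|\le\varepsilon$ and $f\in W^{k,p}(\Omega)\cap W^{k,q}(\Omega)$.*

*Proof.* Write $D=D_k$ and fix $s\in(1,p)$. On the linear space of functions $h$ with $N_kh\in L^s+L^\infty$, define the sublinear operator $Th=M(DEh)$. For a function $H$ on $\mathbb R^n$, write $TH=T(H|_\Omega)$. Proposition 3 gives $Th\le CMM(N_kh)$. Hence (W) and (F3) give
$$\lambda^p|\{Th>\lambda\}|\le C\int_\Omega(Dh)^p\qquad(h\in W^{k,p}(\Omega)),\tag{4}$$
$$\|TH\|_s\le C\|DH\|_s,\qquad\|TH\|_\infty\le C\|DH\|_\infty.\tag{5}$$

Put $F=Ef$, $G=Tf=M(DF)$, and $g=Df$ on $\Omega$. For $i\in\mathbb Z$, let
$$U_i=\{G>2^i\},\qquad\mu_i=2^{ip}|U_i|,\qquad e_i=2^{ip}|\{g>2^i\}|.$$
By (4), the sequence $\mu$ is bounded. Let $F_i$ be the truncation (F4) of $F$ at level $2^i$. Since $DF\le G$ a.e., we have, almost everywhere,
$$DF_i\le C2^i,\qquad D(F-F_i)\le CG\mathbf 1_{U_i},\tag{6}$$
$$DF_i\le g\mathbf 1_{\{g\le2^i\}}+C2^i\mathbf 1_{U_i}\quad\text{on }\Omega.\tag{7}$$

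Let $m$ be a large integer. Until $m$ is fixed, constants do not depend on it. For $j\in\mathbb Z$, set
$$v=\frac1m\sum_{i=j+m+1}^{j+2m}F_i,\qquad w=\frac1m\sum_{i=j-2m}^{j-m-1}F_i .$$
Then $G\le Tw+T(F-v)+T(v-w)$. We estimate the three terms.

*First term.* By (5) and (6), $Tw\le C2^{j-m}\le2^j/3$ when $m$ is large.

*Second term.* By (6), $D(F-v)\le CG\mathbf 1_{U_{j+m}}$. So (5) gives
$$2^{jp}|\{T(F-v)>2^j/3\}|\le C2^{j(p-s)}\int_{U_{j+m}}G^s\le C\sum_{i\ge m}2^{-i(p-s)}\mu_{j+i}.$$

*Third term.* The function $v-w\in W^{k,\infty}(\mathbb R^n)$ and its derivatives vanish a.e. outside $U_{j-2m}$, which has finite measure. Thus (4) applies to it. By (7), on $\Omega$,
$$D(v-w)\le2g\,\mathbf 1_{U_{j-2m}\cap\{g\le2^{j+2m}\}}+\frac Cm\sum_{|i-j|\le2m}2^i\mathbf 1_{U_i}.$$
At each point the last sum is at most twice its largest term. So the integral of its $p$-th power is at most $2^p\sum_{|i|\le2m}\mu_{j+i}$. Splitting according to whether $g\le2^{j-3m}$, we also have
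$$\int_{\Omega\cap U_{j-2m}\cap\{g\le2^{j+2m}\}}g^p\le2^{-mp}\mu_{j-2m}+2^{5mp}e_{j-3m}.$$
Since $2^{-mp}\le m^{-p}$, (4) now gives
$$2^{jp}|\{T(v-w)>2^j/3\}|\le C2^{5mp}e_{j-3m}+Cm^{-p}\sum_{|i|\le2m}\mu_{j+i}.$$

Together, the three estimates say that $\mu\le b+\mathcal K\mu$, where
$$b_j=C2^{5mp}e_{j-3m},\qquad(\mathcal K\mu)_j=\sum_i\kappa_i\mu_{j+i},$$
$$\kappa_i=Cm^{-p}\mathbf 1_{|i|\le2m}+C2^{-i(p-s)}\mathbf 1_{i\ge m}.$$
Because $p>1$, we can fix $m$ with $\sum\kappa_i\le1/4$. Then fix $\varepsilon\in(0,p-s)$ with $\sum\kappa_i2^{\varepsilon|i|}\le1/2$.

Since $\mu$ is bounded, $\mathcal K^L\mu\to0$ uniformly as $L\to\infty$. Iteration therefore gives $\mu\le\sum_{L\ge0}\mathcal K^Lb$. For $|q-p|\le\varepsilon$, the operator $\mathcal K$ has norm at most $1/2$ on $\ell^1$ with weight $2^{j(q-p)}$. Hence
$$\int G^q\le C\sum_j2^{j(q-p)}\mu_j\le C\sum_j2^{j(q-p)}e_j\le C\int_\Omega g^q .$$
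As $DEf\le G$, the proposition follows. ∎

Taking $q=p$ completes the proof of B(i).

For B(ii), let $|q-p|\le\varepsilon$. If $W^{k,p}(\Omega)\cap W^{k,q}(\Omega)$ is dense in $W^{k,q}(\Omega)$, then Proposition 4 gives extensions of all $W^{k,q}$-functions by passing to the limit. For $q\ge p$ this density always holds, as one sees by multiplying with compactly supported cutoffs on $\mathbb R^n$. Conversely, on a $W^{k,q}$-extension domain the restrictions of $C_c^\infty(\mathbb R^n)$ are dense. Theorem B is proved. ∎

## 5. Proof of Theorem A

The implication (d)⇒(c) is trivial, and (c)⇒(b) is Morrey's inequality in $\mathbb R^n$.

**Lemma 5.** *If (b) holds, then $\Omega$ is regular, and there are $\lambda\ge1$ and $r_0>0$ such that*
$$|u(x)-u(y)|\le C|x-y|^{1-n/p}\|\nabla u\|_{L^p(\Omega(x,\lambda|x-y|))}\tag{8}$$
*for all continuous $u\in W^{1,p}_{\rm loc}(\Omega)$ and $|x-y|\le r_0$.*

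*Proof.* Put $r=|x-y|$. We may assume that $u(x)=1$, $u(y)=0$, and the right side of (8) is finite. Apply (b) to $\min(1,u_+)\,\big(1-|\cdot-x|/(\lambda r)\big)_+$. For $r\le\min(\theta,1/\lambda)$ this gives
$$1\le Cr^{1-n/p}\|\nabla u\|_{L^p(\Omega(x,\lambda r))}+C\lambda^{n/p-1}.$$
Choosing $\lambda$ large proves (8).

For $r\le\min(r_0,\operatorname{diam}\Omega/3)$, connectedness provides $y\in\Omega$ with $|x-y|=r$. Applying (8) to $u=|\cdot-x|$ gives $|\Omega(x,\lambda r)|\ge cr^n$. Thus $\Omega$ is regular. ∎

### (b)⇒(d)

By (8), if $u\in W^{1,p}(\Omega\cap B)$ for every ball $B$, then
$$\inf_c\|u-c\|_{L^p(\Omega(x,r))}\le Cr\|\nabla u\|_{L^p(\Omega(x,\lambda r))}\qquad(x\in\Omega,\ r\le r_0).\tag{9}$$
The rest of this step uses only (9), regularity and $1<p<\infty$.

Suppose that $f\in W^{k,p}(\Omega\cap B)$ for every ball $B$. We claim that, for $r\le r_0\lambda^{-k}$,
$$\inf_{P\in\mathcal P_{k-1}}\|f-P\|_{L^p(\Omega(x,r))}\le Cr^k\|\nabla^kf\|_{L^p(\Omega(x,\lambda^kr))}.$$
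Indeed, apply (9) at radius $\lambda^{k-1}r$ to each derivative of order $k-1$. Choose a polynomial $P$ whose derivatives of order $k-1$ are the resulting constants. The claim follows by applying the case $k-1$ to $f-P$.

For larger $r$, take $P=0$ in the definition of $N_k$. We obtain
$$N_kf\le C\big(M((D_kf)^p)\big)^{1/p}.$$
For $p<q\le\infty$, the maximal theorem and Proposition 3 show that $E$ is bounded on $W^{k,q}(\Omega)$. For $q=p$, the weak $(1,1)$ inequality for $M$ gives (W), and Proposition 4 applies. This proves (d).

### (c)⇒(d) for $p=n$

By [GIZ, Theorem 1.11], a $W^{1,n}$-extension domain is regular and satisfies, for some $\lambda\ge1$ and all small $r$,
$$\langle u-u_{\Omega(x,r)}\rangle_{x,r}\le Cr\langle|\nabla u|^n\rangle_{x,\lambda r}^{1/n}.$$
Here $u_A$ is the mean of $u$ over $A$. Telescoping at a Lebesgue point $z\in\Omega(x,r)$ gives
$$|u(z)-u_{\Omega(x,2r)}|\le C\sum_{i\ge0}2^{-i}r\,\langle|\nabla u|^n\rangle^{1/n}_{z,\,3\lambda2^{-i}r}.$$
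Minkowski's inequality and Fubini's theorem now give (9) with $p=n$ and with $4\lambda$ in place of $\lambda$. The preceding step gives (d).

### (a)⇒(b)

If $|x-y|<d(x)/2$, use Morrey's inequality in $B(x,d(x))$. Otherwise take $\gamma$ from (a). The connected set $u(\gamma)$ is covered by the intervals $u(Q)$ with $Q\cap\gamma\ne\emptyset$. Hence
$$|u(x)-u(y)|\le\sum_{Q\cap\gamma\neq\emptyset}\operatorname{osc}_Qu\le C\sum_{Q\cap\gamma\ne\emptyset}\ell(Q)^{1-n/p}\|\nabla u\|_{L^p(Q)}.$$
Take expectations and apply Hölder's inequality, using $(1-n/p)p'=\alpha$. This gives (b).

### (b)⇒(a)

The cubes $Q^*=\frac98Q$ are locally finite in $\Omega$ and have bounded overlap, and $d\approx\ell(Q)$ on $Q^*$. Let $d(x)/2\le|x-y|$. Every curve $\gamma$ from $x$ to $y$ that meets $Q$ satisfies
$$\int_\gamma\mathbf 1_{Q^*}\,ds\ge c\,\ell(Q).\tag{10}$$
This is clear if $\gamma$ leaves $Q^*$. If it does not, then $\ell(Q)\le Cd(x)\le C|x-y|$.

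In particular, $\sum_{Q\cap\gamma\ne\emptyset}\ell(Q)^\alpha\le C\int_\gamma d^{\alpha-1}ds$. So $\alpha$-subhyperbolic domains satisfy (a) with a single curve, as stated in §1.

Now assume (b), and suppose also that $|x-y|\le r_0$. Give sequences indexed by $\mathcal W$ the norm $(\sum\ell(Q)^\alpha|a_Q|^{p'})^{1/p'}$. Consider the convex hull of the sequences $(\mathbf 1_{\gamma\cap Q\ne\emptyset})_Q$, where $\gamma$ runs over rectifiable curves from $x$ to $y$ in $\Omega$. Let $\delta$ be its distance from $0$. It suffices to show that $\delta\le C|x-y|^{1-n/p}$.

By the Hahn–Banach theorem, there is a sequence $(b_Q)$ with
$$\sum_Q\ell(Q)^{n-p}|b_Q|^p\le1,\qquad\sum_{Q\cap\gamma\ne\emptyset}|b_Q|\ge\delta\quad\text{for every such }\gamma.$$
Put $\rho=\sum|b_Q|\ell(Q)^{-1}\mathbf 1_{Q^*}$, so that $\|\rho\|_p\le C$. Let $u(z)=\inf\int_\gamma\rho\,ds$, the infimum being over curves from $x$ to $z$ in $\Omega$.

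Since $\rho$ is locally bounded and upper semicontinuous, $u$ is locally Lipschitz and $|\nabla u|\le\rho$ a.e. Also $u(x)=0$, and $u(y)\ge c\delta$ by (10). Now (8) gives $\delta\le C|x-y|^{1-n/p}$. Theorem A is proved. ∎

## 6. The counterexample: proof of Theorem C

We start with a wall and repeatedly replace each wall by slightly displaced, overlapping pieces. Each overlap contains channels of length about $\ell$ and width about $w$. A curve passes through a channel at subhyperbolic cost about $\ell w^{\alpha-1}$. A function can change by $1$ along it with $q$-energy about $w^{n-1}\ell^{1-q}$. For $q<p$, both quantities can be made small.

### 6.1. The domain

Write points as $(x,y,t)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$; for $n=2$ the variable $y$ is absent. Let $\kappa=\min(1/10,4^{-1/\alpha})$. Numbers $\ell_j>0$, $j\ge1$, will be chosen successively in §6.3. Define $w_j$ by
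$$w_j^{n-1}=(4^j\ell_j)^{p-1},\qquad\text{equivalently}\qquad\ell_jw_j^{\alpha-1}=4^{-j}.\tag{11}$$
Since $p>n$, every sufficiently small $\ell_j$ satisfies the following conditions, which we impose:
$$w_j<\ell_j<4^{-j}/10,\qquad w_j\le\kappa w_{j-1}^{n-1}\quad(j\ge2).$$

Choose smooth functions $\omega_j:\mathbb R^{n-2}\to[w_j^{n-1},w_j]$ with
$$\omega_j=w_j\text{ on }2^{-j}\mathbb Z^{n-2},\qquad\operatorname{Lip}\omega_j\le2^{-j},\qquad\int_{[0,1]^{n-2}}\omega_j\le C_jw_j^{n-1},\tag{12}$$
where $C_j$ is independent of $\ell_j$. For $n=2$, take $\omega_j=w_j$. For $n\ge3$, add to the constant $w_j^{n-1}$ a bump of height $w_j-w_j^{n-1}$ and radius $2^{j+1}w_j$ at each lattice point. In both cases $\omega_{j+1}\le\kappa\omega_j$.

For $e\in\{0,1\}$, let $A_j^e$ be the closed $\ell_j$-neighbourhood of
$$\bigcup_{m\equiv e\ (\mathrm{mod}\ 2)}[m2^{-j},(m+1)2^{-j}].$$
For a finite or infinite binary string $\sigma$, put
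$$X_\sigma=[0,1]\cap\bigcap_iA_i^{\sigma_i},\qquad c_\sigma(y)=\sum_i\sigma_i\omega_i(y),$$
$$\Gamma_\sigma=\{(x,y,c_\sigma(y)):x\in X_\sigma,\ y\in[0,1]^{n-2}\}.$$
Let $K_j$ be the union of the sets $\Gamma_\sigma$ over strings of length $j$, and let $K$ be their union over infinite strings.

The set $K$ is compact, being a continuous image of a closed subset of $[0,1]^{n-1}\times\{0,1\}^{\mathbb N}$. Also $0\in K\subset[0,1]^n$. Since $A_i^0\cup A_i^1=\mathbb R$, every point of $K_j$ is within $\sum_{i>j}w_i$ of $K$. Define
$$\Omega=B(0,10n)\setminus K.$$

For $y\in\mathbb R^{n-2}$, with $\sigma$ running over infinite strings, put
$$Z(y)=\{c_\sigma(y)\},\qquad K^y=\{(x,c_\sigma(y)):x\in X_\sigma\}.$$
Each $Z(y)$ is a Cantor set of length zero, so $|K|=0$. Every $c_\sigma$ is $1$-Lipschitz, so
$$\operatorname{dist}((x,y,t),K)\ge\tfrac12\operatorname{dist}((x,t),K^y)\ge\tfrac12\operatorname{dist}(t,Z(y)).\tag{13}$$

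### 6.2. The domain is $\alpha$-subhyperbolic

Call $\int_\gamma\operatorname{dist}(z,K)^{\alpha-1}ds$ the *cost* of a curve $\gamma$.

**Step 1.** *For every $y$ and every bounded interval $I$,*
$$\int_I\operatorname{dist}(t,Z(y))^{\alpha-1}dt\le C_\alpha|I|^\alpha.\tag{14}$$

A complementary interval $J$ of $Z(y)$ contributes at most $(2/\alpha)|J\cap I|^\alpha$. At most two such intervals meet $I$ without lying in it.

The bounded gaps of generation $j$ are the intervals $(c_\sigma+\sum_{i>j}\omega_i,\ c_\sigma+\omega_j)$ with $|\sigma|=j-1$. Their lengths lie between $\frac89\omega_j$ and $\omega_j$. Let $j_0$ be the least generation of a gap contained in $I$, if there is one. Then $\omega_{j_0}\le\frac98|I|$. No gap of an earlier generation separates two gaps contained in $I$, so $I$ contains at most $2^{j-j_0}$ gaps of generation $j$. Their total contribution is at most
$$C\sum_{j\ge j_0}2^{j-j_0}(\kappa^{j-j_0}\omega_{j_0})^\alpha\le C|I|^\alpha.$$

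**Step 2.** *If $s,s'\notin Z(y)$, then $(x,y,s)$ and $(x,y,s')$ are joined outside $K$ by a curve of cost at most $C|s-s'|^\alpha$. The curve can be taken arbitrarily close to the segment between them.*

Take $j$ large. Let $b$ be an odd multiple of $2^{-j}$ nearest to $x$, and let $y_j\in2^{-j}\mathbb Z^{n-2}$ be nearest to $y$. Move the endpoints horizontally to $(b,y_j,s)$ and $(b,y_j,s')$. The cost of these moves tends to $0$ as $j\to\infty$.

Work in the plane $y=y_j$, and write $\ell=\ell_j$ and $w=w_j=\omega_j(y_j)$. The $2^{j-1}$ heights $c=c_\sigma(y_j)$ with $|\sigma|=j-1$ are more than $8w$ apart, and
$$K^{y_j}\subset\bigcup_c\Big(A_j^0\times[c,c+\tfrac w9]\ \cup\ A_j^1\times[c+w,c+\tfrac{10w}9]\Big).$$
Within distance $5\ell$ of $b$, the set $A_j^0$ is given by $x\le b+\ell$, and $A_j^1$ is given by $x\ge b-\ell$. Consider the polygonal path
$$(b,c-w)\to(b+2\ell,c-w)\to(b+2\ell,c+\tfrac w2)\to(b-2\ell,c+\tfrac w2)\to(b-2\ell,c+2w)\to(b,c+2w).$$
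It has length at most $11\ell$ and stays at distance at least $w/3$ from $K^{y_j}$. By (11) and (13), its cost is at most $66\cdot4^{-j}$.

The windows $[c-w,c+2w]$ contain $Z(y_j)$ in their interiors. For large $j$ they contain neither $s$ nor $s'$. Follow the vertical segment, replacing its part in each window by the path above. The detours cost at most $66\cdot2^{j-1}4^{-j}$ in total, which tends to $0$. By (13) and (14), the remaining vertical pieces cost at most $2C_\alpha|s-s'|^\alpha$.

**Step 3.** Let $z=(x,y,s)$ and $z'=(x',y',s')$ be distinct points outside $K$. After vertical moves of arbitrarily small length and cost, we may assume that $s\notin Z(y)$ and $s'\notin Z(y')$. Put $r=|z-z'|$.

By (14), for a large constant $\Lambda=\Lambda(\alpha)$ there is $t\in[s,s+\Lambda r]$ with $\operatorname{dist}(t,Z(y))\ge2r$. Then $\operatorname{dist}(t,Z(y''))\ge r$ for every $y''$ between $y$ and $y'$. By (13), the horizontal segment from $(x,y,t)$ to $(x',y',t)$ has cost at most $2r^\alpha$. Applying Step 2 at both ends, we join $z$ to $z'$ within $B(z,Cr)\setminus K$ at cost at most $Cr^\alpha$.

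Now let $z,z'\in\Omega$, with $r$ smaller than a sufficiently small constant.

- If $|z|\le3n$, the curve just constructed lies in $B(0,5n)$, where $d=\operatorname{dist}(\cdot,K)$.
- If $|z|>3n$, move both points radially inward by $r$ and join the new points by a segment. This curve stays at distance at least $1$ from $K$ and satisfies $\int_\gamma d^{\alpha-1}ds\le Cr^\alpha$.

Since $\Omega$ is dense in the ball, these curves also show that $\Omega$ is connected. So $\Omega$ is an $\alpha$-subhyperbolic domain.

### 6.3. Functions that do not extend

Call an order $k$ *admissible* if $k=1$ or $n=2$. Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$g(\tau)=\tau^{k-1}\chi(\tau)\mathbf 1_{\tau>0}.$$
Let $\mathcal A_j^k$ be the class of functions
$$u=\psi+\sum_{|\sigma|=j}h_\sigma(x,y)\,g(t-c_\sigma(y)),$$
where $\psi$ is smooth and supported in $[0,1]^{n-1}\times[0,3]$, and each $h_\sigma$ is smooth and supported in $X_\sigma\times[0,1]^{n-2}$. Such functions are smooth off the null set $K_j$. Their derivatives below are the classical derivatives off $K_j$, and these are bounded.

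**Lemma 6.** *Fix the construction through stage $j-1$. Let $k$ be admissible, let $u\in\mathcal A_{j-1}^k$, and let $1<q<p$. For every sufficiently small $\ell_j$ there is $u'\in\mathcal A_j^k$ with*
$$\int\big(D_k(u'-u)\big)^q\le C\ell_j^{\,p-q},$$
*where $C$ is independent of $\ell_j$.*

*Proof.* Write $\ell,w,\omega$ for $\ell_j,w_j,\omega_j$. It suffices to treat one term $u=h\,g(\tau)$, where $\tau=t-c_\sigma(y)$. By (11), the bound to be proved is $Cw^{n-1}\ell^{1-q}$.

Let $H$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
$$\xi(x)=\sum_{m=1}^{2^j-1}(-1)^{m-1}H\Big(\frac{x-m2^{-j}}\ell\Big).$$
Then $h(1-\xi)$ is supported where $x\in X_{\sigma0}$, and $h\xi$ is supported where $x\in X_{\sigma1}$. Hence
$$\tilde u=h(1-\xi)g(\tau)+h\xi\,g(\tau-\omega)\in\mathcal A_j^k .$$
We take $u'$ to differ from $\tilde u$ by a smooth function supported in $[0,1]^{n-1}\times[0,3]$.

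*Case $k=1$.* Put $u'=u-h\xi\mathbf 1_{0<\tau\le\omega(y)}$. The difference $u'-\tilde u$ vanishes for $\tau\le1$ and is smooth. By (12),
$$\int\big(D_1(u'-u)\big)^q\le C\int_{[0,1]^{n-2}}\omega\,dy\int_0^1(1+|\xi'|^q)\,dx\le Cw^{n-1}\ell^{1-q}.$$

*Case $n=2$.* Here $\omega=w$, and $c_\sigma$ is constant. Let $\rho_0$ be smooth and nondecreasing, with $\rho_0(\tau)=1$ for $\tau\le1$ and $\rho_0(\tau)=\tau$ for $\tau\ge2$. Put $\rho(\tau)=\ell\rho_0(\tau/\ell)$, so that $\rho\approx\ell+\tau$ for $\tau\ge0$.

Define $\Xi(x,\tau)$ by the formula for $\xi$, with $\rho(\tau)$ in place of $\ell$. Set
$$\Delta(\tau)=g(\tau-w)-g(\tau),\qquad u'=u+h\,\Xi\,\Delta .$$
Then $u'-\tilde u=h(\Xi-\xi)\Delta$. This is smooth, because $\Xi=\xi$ for $\tau\le\ell$, the function $\Delta$ is smooth for $\tau>w$, and $w<\ell$.

Derivatives of $\Xi$ of order $a\ge1$ are $O(\rho^{-a})$. For each $\tau$, they are supported in a set of $x$ of length $O(\rho)$. The function $\Delta$ is supported in $[0,3]$, and for $0\le b\le k$,
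$$|\Delta^{(b)}(\tau)|\le\begin{cases}C\min(1,\ell^{k-1-b}),&0<\tau<w,\\ Cw\min(1,\rho^{k-2-b}),&w<\tau<3.\end{cases}$$
The first bound holds because $\Delta=-\tau^{k-1}$ there. The second follows from the mean value theorem.

Expand a derivative of $h\Xi\Delta$ of order at most $k$ by the Leibniz rule. Terms in which $\Xi$ is not differentiated are $O(\mathbf 1_{0<\tau<w}+w)$. Since $a+b\le k$, the other terms are $O(\ell^{-1})$ for $0<\tau<w$ and $O(w\rho^{-2})$ for $\tau>w$. Therefore
$$\int\big(D_k(u'-u)\big)^q\le C\Big(w+w\ell^{1-q}+w^q\int_0^3\rho^{1-2q}d\tau\Big)\le C\big(w\ell^{1-q}+w^q\ell^{2-2q}\big).$$
As $w<\ell$, this is at most $Cw\ell^{1-q}$. ∎

We now choose the numbers $\ell_j$. Fix exponents $1<q_j\uparrow p$.

For each admissible $k$, once stage $k-1$ is fixed, start with the function
$$u_{k,k-1}=h(x,y)g(t)\in\mathcal A^k_{k-1}$$
associated with the string $\sigma=0\cdots0$. Here $X_\sigma\supset[0,2^{1-k}]$, and $\int_0^\infty g^{(k)}=-(k-1)!$. So we can choose $h$ with
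$$\int\partial_t^ku_{k,k-1}=2.$$

At stage $j$, apply Lemma 6 to the finitely many functions $u_{k,j-1}$ with admissible $k\le j$. Choose $\ell_j$ so small that the resulting functions $u_{k,j}\in\mathcal A_j^k$ satisfy
$$\|D_k(u_{k,j}-u_{k,j-1})\|_{L^q}\le2^{-j}\qquad\text{for all }1\le q\le q_j.$$
This is possible because all supports lie in one bounded box.

Fix an admissible $k$ and $1\le q<p$. The functions $u_{k,j}$ and their classical derivatives up to order $k$ converge in $L^q$ as $j\to\infty$. Each compact subset of $\Omega$ misses $K_j$ for large $j$. So the limit $u$ belongs to $W^{k,q}(\Omega)$, and its weak derivatives are the limits of those derivatives. It vanishes near $\partial B(0,10n)$, and
$$\int_\Omega\partial_t^ku\ge2-\sum_{j\ge1}2^{-j}=1.$$

Suppose that $u$ had an extension $F\in W^{k,q}(\mathbb R^n)$. The restriction of $F$ to $B(0,10n)$ would have compact support in that ball. Since $|K|=0$, we would get
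$$\int_\Omega\partial_t^ku=\int_{B(0,10n)}\partial_t^kF=0,$$
a contradiction.

Finally, suppose that $\Omega$ were $\tau$-subhyperbolic with $0<\tau<\alpha$. By Theorem A it would be a $W^{1,q}$-extension domain for $q=\frac{n-\tau}{1-\tau}<p$, which we have just excluded. Theorem C is proved. ∎

**Remark.** The range $q\ge p$ in Theorem A(d) is sharp for every $p>n\ge2$ and each order $k$ separately. For $n\ge3$, let $\Omega'$ be the planar example with exponent $p$. Products of $W^{1,p}$-extension domains are $W^{1,p}$-extension domains [KZh], so $\Omega'\times\mathbb R^{n-2}$ is one. Multiply the functions above by a bump of integral $1$ in the extra variables. The same integration argument shows that $W^{k,q}$-extension fails for every $k$ and every $q<p$. For $n\ge3$ and $k\ge2$, I do not determine whether such an example can also be $\frac{p-n}{p-1}$-subhyperbolic.
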